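# A short proof of the uniform partial $C^0$ estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kewei Zhang proved that the Bergman functions of a polarized Kähler manifold with a Ricci lower bound and a Sobolev bound satisfy $b\le\rho_{Dk}\le B$ for all $k\ge1$, with uniform $D,b,B$. The known proof rests on the work of Liu and Székelyhidi, and through it on Cheeger–Colding theory and pseudolocality for the Ricci flow. We give a direct proof from volume comparison, the Li–Yau heat kernel bounds, Bochner formulas and Hörmander's estimate. No limit space appears, and the constants are effective.

## 1. Introduction

A *polarized Kähler manifold* $X=(X,\omega,L,h)$ is a compact connected Kähler manifold of complex dimension $n\ge2$, with a Hermitian holomorphic line bundle $(L,h)$ whose Chern connection has curvature $-i\omega$. Its Bergman functions are
$$
\rho_k(p)=\max\Big\{|S(p)|^2:\ S\in H^0(X,L^k),\ \int_X|S|^2\,\frac{(k\omega)^n}{n!}\le1\Big\}.
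$$
Equivalently, $\rho_k=\sum|S_i|^2$ for an orthonormal basis $\{S_i\}$. We give a new proof of the following main theorem of [Zha].

**Theorem 1** (Zhang). *Given $n$ and $A$, there are a positive integer $D$ and constants $b,B>0$ with the following property. Let $X$ be a polarized Kähler manifold of dimension $n$ with $\operatorname{Ric}(\omega)\ge-\omega$ and*
$$
\Big(\int_X|u|^{\frac{2n}{n-1}}\omega^n\Big)^{\frac{n-1}{n}}\le A\int_X\big(u^2+|\nabla u|^2\big)\,\omega^n\qquad\text{for all }u\in W^{1,2}(X).
$$
*Then $b\le\rho_{Dk}\le B$ on $X$ for every $k\ge1$.*

### Previous work

Uniform lower bounds for $\rho_k$, called partial $C^0$ estimates, originate in Tian's work on Kähler–Einstein surfaces [T2]. Donaldson and Sun [DS] proved such an estimate under noncollapsing and two-sided Ricci bounds. Chen and Wang [CW] treated Fano manifolds with a Ricci lower bound, using the Kähler–Ricci flow. Liu and Székelyhidi [LS] treated arbitrary polarizations with a Ricci lower bound.

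Zhang deduced Theorem 1 from [LS, Proposition 3.1] by compactness and rescaling. That deduction is short, and the difficulty lies in the cited proposition. Its proof uses:

- Cheeger–Colding theory;
- holomorphic charts on almost Euclidean balls, built with Perelman's pseudolocality theorem;
- cutoff functions around the singular set of a limit cone;
- the Donaldson–Sun analysis of holonomy on the rest of the cone.

This is the simplest complete proof of Theorem 1 that I know of. Later work also uses limit spaces. Zhou [Zho] showed that $b$ cannot be taken arbitrarily close to the Euclidean value $(2\pi)^{-n}$. Guo, Song and Sturm [GSS] proved a version for klt spaces with two-sided Ricci bounds.

### What is new

We replace this machinery by three short lemmas on the given smooth manifold. Write $\omega=g(J\cdot,\cdot)$ and $dV=\omega^n/n!$. For $0<\kappa\le1$, let $\mathcal K(n,\kappa)$ be the class of polarized Kähler manifolds of dimension $n$ with
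$$
\operatorname{Ric}\ge-g,\qquad \operatorname{vol}B(x,r)\ge\kappa r^{2n}\quad(x\in X,\ 0<r\le1).
$$
If $X$ is in this class, so is $X_k:=(X,k\omega,L^k,h^k)$ for every integer $k\ge1$.

**Theorem 2.** *There is $\gamma=\gamma(n)$ such that the following holds with $\Lambda=(2/\kappa)^\gamma$. If $X\in\mathcal K(n,\kappa)$ and $p\in X$, then $\rho_k(p)\le\Lambda$ for all $k\ge1$, and*
$$
\rho_m(p)\ge\Lambda^{-1}\quad\text{for some integer }1\le m\le e^{\Lambda}.
$$

Theorem 1 follows in a few lines (Section 5). Both the proof and the explicit dependence on $\kappa$ appear to be new. The earlier arguments obtain their constants by contradiction.

On $\mathbb C^n$, the model peak section is $e^{-f/2}\zeta$, where $f=|z|^2/2$ and $\zeta$ is a unit section with connection form $\frac12d^cf$. We imitate it as follows.

1. Volume comparison *on the unit circle bundle of $L$* gives a local unit section of a bounded power of $L$, with bounded connection form. This disposes of holonomy.
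2. We take $e^{-f}$ to be the heat kernel at $p$. At a suitable scale, $\nabla^2f$ is close in $L^2$ to a constant multiple of $g$.
3. We put the unit section in Coulomb gauge for the measure $e^{-f}dV$. Bochner's formula then forces its connection form to be close to the model one.

Hörmander's estimate finishes the proof, as in Tian's peak section method [T1] and in [DS].

Step 2 is Ni's entropy formula [N], the linear analogue of Perelman's. It is used to detect conical scales in [CJN], for example. A related use of $e^{-f}$ as a Hermitian weight, on Kähler–Ricci tangent flows, appears in [H]. Viewing sections as Fourier modes on the circle bundle is classical; see [Ze]. The new ingredients are Steps 1 and 3.

## 2. Standard tools

Throughout, $C$ and $c$ denote positive constants that depend only on $n$ and $\kappa$ and may change from line to line. Every $C$ and $1/c$ is at most $(2/\kappa)^{\gamma}$ for some $\gamma=\gamma(n)$. Constants $C_n,c_n$ depend only on the dimension. We use the following textbook facts.

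**Volume comparison** (Bishop–Gromov). On a closed Riemannian $N$-manifold with $\operatorname{Ric}\ge-2g$,
$$
\operatorname{vol}B(x,r)\le C_Nr^Ne^{C_Nr}\quad(r>0),\qquad
\operatorname{vol}B(x,r)\ge c_Nr^N\operatorname{vol}B(x,1)\quad(r\le1).\tag{1}
$$

**Heat kernel bounds** ([LY]; see also [SC, Chapter 5]). Let $H_t(x,y)$ be the heat kernel of $\partial_t=\frac12\Delta$. If $\operatorname{Ric}\ge-g$ and $0<t\le1$, then, with $r=\operatorname{dist}(x,y)$,
$$
c_ne^{-C_nr^2/t}\le\operatorname{vol}B(x,\sqrt t)\,H_t(x,y)\le C_ne^{-c_nr^2/t}.
$$
For $X\in\mathcal K(n,\kappa)$ this gives
$$
c\,t^{-n}e^{-C_nr^2/t}\le H_t(x,y)\le Ct^{-n},\qquad
\int_Xe^{r/\sqrt t}H_t(x,y)\,dV(y)\le C.\tag{2}
$$
The last bound follows from (1) by summing over annuli of width $\sqrt t$.

**Hörmander's estimate** [D, Chapter VIII]. Suppose $X$ is polarized and $\operatorname{Ric}\ge-\frac12g$. If $s$ is a smooth section of $L$ and $S$ is its orthogonal projection to $H^0(X,L)$, then
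$$
\int_X|s-S|^2dV\le2\int_X|\bar\partial s|^2dV.\tag{3}
$$

**The weighted Bochner formula** (Lichnerowicz, Bakry–Émery; see [Lo]). Let $\mu=e^{-f}dV$ with $f$ smooth. The adjoint of $d$ in $L^2(\mu)$ is $d_\mu^*=d^*+\iota_{\nabla f}$. For smooth real 1-forms $\beta,\eta$,
$$
\int\big(\langle d\beta,d\eta\rangle+d_\mu^*\beta\;d_\mu^*\eta\big)\,d\mu
=\int\big(\langle\nabla\beta,\nabla\eta\rangle+(\operatorname{Ric}+\nabla^2f)(\beta,\eta)\big)\,d\mu.\tag{4}
$$
Here the wedge product of two orthonormal covectors has norm $1$, so $|d\eta|^2\le2|\nabla\eta|^2$.

We also need the usual bounds for holomorphic sections (compare [DS]). For $X\in\mathcal K(n,\kappa)$ and $S\in H^0(X,L)$,
$$
\sup_X\big(|S|^2+|\nabla S|^2\big)\le C\int_X|S|^2dV.\tag{5}
$$
Here is a proof. Since $S$ is holomorphic, $\nabla^*\nabla S=nS$. Commuting derivatives, and using that the curvature $-i\omega$ is parallel, gives
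$$
\tfrac12\Delta|S|^2\ge-n|S|^2,\qquad
\tfrac12\Delta|\nabla S|^2\ge\langle\operatorname{Ric}(\nabla S),\nabla S\rangle-(n+2)|\nabla S|^2.
$$
So $U=|S|^2+|\nabla S|^2$ satisfies $\frac12\Delta U\ge-(n+3)U$, and $e^{(n+3)t}\int H_t(x,\cdot)\,U\,dV$ is nondecreasing in $t$. Comparing $t\to0$ with $t=1$ and using (2), we get $U(x)\le C\int U\,dV=C(n+1)\int|S|^2dV$.

## 3. Three lemmas

### A unit section with bounded derivative

**Lemma 1.** *Let $X\in\mathcal K(n,\kappa)$ and $p\in X$. There are an integer $1\le q\le C$ and a smooth section $\zeta$ of $L^q$ over $B(p,c)$ with $|\zeta|=1$ and $|\nabla\zeta|\le C$.*

*Proof.* Let $P\subset L$ be the unit circle bundle. Give it the metric $g_P=g+\vartheta^2$, where $\vartheta$ is the real connection form. Then $P\to X$ is a Riemannian submersion whose fibres are geodesics of length $2\pi$. Let $T$ be the unit vertical field, and let $\tilde\xi$ be the horizontal lift of $\xi\in TX$. Since $d\vartheta=\pm\omega$, O'Neill's formulas [Be, Chapter 9] give
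$$
\operatorname{Ric}_P(\tilde\xi,\tilde\xi)=\operatorname{Ric}(\xi,\xi)-\tfrac12|\xi|^2,\qquad
\operatorname{Ric}_P(T,T)=\tfrac n2,\qquad
\operatorname{Ric}_P(T,\tilde\xi)=0.
$$
The mixed term vanishes because $d^*\omega=0$. Hence $\operatorname{Ric}_P\ge-2g_P$.

Fix $z_0$ in the fibre $P_p$, and put $\delta=\max_{z\in P_p}\operatorname{dist}_P(z_0,z)>0$. Lifting paths horizontally shows that the preimage of $B(p,\delta)$ lies in $B_P(z_0,2\delta)$. If $\delta\le1$, then (1), applied in dimension $2n+1$, gives
$$
2\pi\kappa\,\delta^{2n}\le\operatorname{vol}B_P(z_0,2\delta)\le C_n\delta^{2n+1}.
$$
So in all cases $\delta\ge c$.

Smooth the function $\operatorname{dist}_P(z_0,\cdot)$ to obtain a real function $F\in C^\infty(P)$ with $|\nabla F|\le2$ and with oscillation at least $\delta/2$ on $P_p$. Expand $F(e^{i\theta}z_0)=\sum_jF_je^{ij\theta}$, where $F_{-j}=\overline{F_j}$. The oscillation bound and Parseval's identity give
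$$
\sum_{j\ge1}|F_j|\ge\frac\delta8,\qquad\sum_{j\ge1}j^2|F_j|^2\le2.
$$
Let $Q=\lceil512\,\delta^{-2}\rceil\le C$. By Cauchy–Schwarz, $\sum_{j>Q}|F_j|\le\sqrt{2/Q}\le\delta/16$. Hence $|F_q|\ge\delta/(16Q)\ge c$ for some $1\le q\le Q$.

Define a smooth section of $L^q$ by
$$
\sigma(x)=\frac1{2\pi}\int_0^{2\pi}F(e^{i\theta}z)\,(e^{i\theta}z)^{\otimes q}\,d\theta,\qquad z\in P_x.
$$
This does not depend on the choice of $z$, and $|\sigma(p)|=|F_q|$. Differentiating along a curve, with $z$ parallel along it, gives $|\nabla_\xi\sigma|\le2|\xi|$. So $|\sigma|\ge|F_q|/2$ on $B(p,|F_q|/4)$. Take $\zeta=\sigma/|\sigma|$ on this ball. ∎

### A good scale for the heat kernel

**Lemma 2.** *Let $X\in\mathcal K(n,\kappa)$ and $p\in X$. Put*
$$
f_t=-\log H_t(p,\cdot),\qquad\mu_t=e^{-f_t}dV,\qquad E(t)=\int|t\nabla^2f_t-g|^2\,d\mu_t.
$$
*Then $\int_0^1E(t)\,\frac{dt}t\le C$.*

*Proof.* We drop the subscript $t$. The measure $\mu$ has mass $1$. Set
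$$
\mathcal N(t)=\int f\,d\mu,\qquad I(t)=\int|\nabla f|^2d\mu=\int\Delta f\,d\mu.
$$
The heat equation reads $\partial_tf=-\frac12d_\mu^*df$. Integration by parts gives $\mathcal N'=\frac12I$ and
$$
I'=\int\big(\nabla^2f(\nabla f,\nabla f)-(d_\mu^*df)^2\big)\,d\mu.
$$
By (4) with $\beta=\eta=df$,
$$
I'=-\int\big(|\nabla^2f|^2+\operatorname{Ric}(\nabla f,\nabla f)\big)\,d\mu\le I-\int|\nabla^2f|^2d\mu.\tag{6}
$$

By (2), $|\mathcal N(t)-n\log t|\le C$ on $(0,1]$. Since $I'\le I$, we have $I(t)\le2I(t')$ for $t'\in[t/2,t]$. Therefore
$$
tI(t)\le4\int_{t/2}^tI=8\big(\mathcal N(t)-\mathcal N(t/2)\big)\le C.
$$
So $W=tI+2\mathcal N-2n\log t$ satisfies $|W|\le C$ on $(0,1]$. By (6),
$$
\frac Et=t\int|\nabla^2f|^2d\mu-2I+\frac{2n}t\le tI-tI'-2I+\frac{2n}t=tI-W'.
$$
Integrate over $[t_0,1]$ and let $t_0\to0$. ∎

### Coclosed and almost closed forms are small

We will control $\nabla^2f$ only in $L^2$. For this reason we test (4) against a bounded form.

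**Lemma 3.** *Let $\mu=e^{-f}dV$ be a smooth probability measure on a closed Riemannian manifold, and write $\|\cdot\|_r$ for the norm of $L^r(\mu)$. Suppose that $\operatorname{Ric}+\nabla^2f\ge(\frac14-w)g$ for a continuous function $w\ge0$. Then every smooth real 1-form $\beta$ with $d_\mu^*\beta=0$ satisfies*
$$
\|\beta\|_1^2\le\big(1+\|\beta\|_2\big)\big(2\|d\beta\|_2^2+4\|w\|_2\|\beta\|_2\big).
$$

*Proof.* Let $\lambda=\sqrt{1+|\beta|^2}$ and $\eta=\beta/\lambda$. Then $\nabla_\xi\eta=M\nabla_\xi\beta$, where
$$
M=\lambda^{-1}(\mathrm{Id}-\eta\otimes\eta)
$$
is symmetric with eigenvalues in $[0,1]$. Since $M\ge M^2$,
$$
\langle\nabla\beta,\nabla\eta\rangle\ge|\nabla\eta|^2\ge\tfrac12|d\eta|^2\ge\langle d\beta,d\eta\rangle-\tfrac12|d\beta|^2.
$$
Also, since $|\beta|\le\lambda$,
$$
(\operatorname{Ric}+\nabla^2f)(\beta,\eta)\ge\frac{|\beta|^2}{4\lambda}-w|\beta|.
$$
Substituting both inequalities in (4) gives
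$$
\int\frac{|\beta|^2}\lambda\,d\mu\le2\|d\beta\|_2^2+4\|w\|_2\|\beta\|_2.
$$
Finally, $\|\beta\|_1^2\le\int\lambda\,d\mu\cdot\int\lambda^{-1}|\beta|^2\,d\mu$ and $\int\lambda\,d\mu\le1+\|\beta\|_2$. ∎

## 4. Proof of Theorem 2

The upper bound is (5) applied to $X_k$.

For the lower bound, let $R\ge2$ be a large parameter and put $\varepsilon=R^{-8}$. **No constant below depends on $R$.** We impose finitely many conditions of the form $R\ge C$, and fix $R$ at the end.

### Step 1. Choice of the power $m$

By Lemma 2, there is a time $t$ with
$$
\varepsilon e^{-C/\varepsilon^2}\le t\le\varepsilon,\qquad E(t)\le\varepsilon^2.\tag{7}
$$
Let $\ell=\lceil1/(R^2t)\rceil$. Lemma 1, applied to $X_\ell$, gives $q\le C$ and a unit section $\zeta_0$ of $L^{q\ell}$ near $p$. Assume $R^2\ge C\ge q$, and set
$$
j=\lceil R^2/q\rceil,\qquad m=jq\ell,\qquad\tau=mt,\qquad\zeta=\zeta_0^{\otimes j}.
$$
We have $1\le R^2\ell t\le2$ and $R^2\le jq\le2R^2$. Hence $1\le\tau\le4$.

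From now on we work on $X_m$. Thus $g,\omega,L,dV$, distances and norms all refer to the rescaled structure. Write the probability measure $\mu_t$ as $\mu=e^{-f}dV$, so that $f=f_t+n\log m$. Let $\|\cdot\|_r$ be the norm of $L^r(\mu)$.

Since $1/m\le t\le\varepsilon$, the Ricci bound and (7) become
$$
\operatorname{Ric}\ge-\varepsilon g,\qquad\|\tau\nabla^2f-g\|_2\le\varepsilon.\tag{8}
$$
Since $1\le\tau\le4$, the bounds (2) give
$$
e^{-f}\le C\ \text{ on }X,\qquad e^{-f}\ge c\ \text{ on }B(p,1),\qquad\int e^{\operatorname{dist}(p,\cdot)/2}\,d\mu\le C.\tag{9}
$$

Passing from $X_\ell$ to $X_m$ multiplies lengths by $\sqrt{jq}\ge R$. So $\zeta$ is a unit section of $L$ over a ball $B(p,3c_0R)$, where $c_0$ is a constant of type $c$. It satisfies $|\nabla\zeta|\le Cj/\sqrt{jq}\le CR$. On this ball, define a real 1-form $a$ by $\nabla\zeta=-ia\otimes\zeta$. Then
$$
da=\omega,\qquad|a|\le CR.\tag{10}
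$$

Assume $c_0R\ge1$. Choose a smooth function $\chi:X\to[0,1]$ with $|d\chi|\le1$, equal to $1$ on $B(p,c_0R)$ and compactly supported in $B(p,3c_0R)$. Let $Z=X\setminus B(p,c_0R)$. By (9), $\mu(Z)\le Ce^{-c_0R/2}\le CR^{-18}$. Hence
$$
\|R\,\mathbf 1_Z\|_2\le C\varepsilon.\tag{11}
$$

### Step 2. Choice of the phase

Put $d^cf=-df\circ J$. We will use the identities
$$
(d^cf)^{0,1}=i\bar\partial f,\qquad
dd^cf=\nabla^2f(J\cdot,\cdot)-\nabla^2f(\cdot,J\cdot),\qquad
d^cf=\iota_{\nabla f}\,\omega=d_\mu^*\omega.\tag{12}
$$
Consider the smooth 1-form on $X$
$$
\alpha=\chi a-\tfrac\tau2d^cf.
$$
By (8), $\|df\|_2^2=\int\Delta f\,d\mu\le C$. With (10), this gives $\|\alpha\|_2\le CR$. Moreover,
$$
d\alpha=d\chi\wedge a+(\chi-1)\omega+\big(\omega-\tfrac\tau2dd^cf\big).
$$
The first two terms are bounded pointwise by $CR\,\mathbf 1_Z$. By (12), the third is bounded by $C|\tau\nabla^2f-g|$. So (8) and (11) give $\|d\alpha\|_2\le C\varepsilon$.

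The function $d_\mu^*\alpha$ has $\mu$-mean zero. Hence the linear elliptic equation $d_\mu^*du=d_\mu^*\alpha$ has a smooth real solution $u$ on $X$. The form $\beta=\alpha-du$ is orthogonal to $du$ in $L^2(\mu)$, and
$$
d_\mu^*\beta=0,\qquad\|\beta\|_2\le\|\alpha\|_2\le CR,\qquad\|d\beta\|_2\le C\varepsilon.
$$

By (8) and $1\le\tau\le4$, Lemma 3 applies with $w=\varepsilon+|\tau\nabla^2f-g|$, and $\|w\|_2\le2\varepsilon$. It gives $\|\beta\|_1^2\le CR^2\varepsilon$, that is,
$$
\|\beta\|_1\le CR^{-3}.
$$
Orthogonality and the last identity in (12) turn this into an $L^2$ bound:
$$
\begin{aligned}
\|\beta\|_2^2=\int\langle\beta,\alpha\rangle\,d\mu
&=\int\langle\beta,\chi a\rangle\,d\mu-\frac\tau2\int\langle d\beta,\omega\rangle\,d\mu\\
&\le CR\|\beta\|_1+C\varepsilon\le CR^{-2}.
\end{aligned}\tag{13}
$$

### Step 3. The peak section

Define a smooth section of $L$ over $X$ by
$$
s=\chi\,e^{-\tau f/2+iu}\,\zeta.
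$$
On the domain of $\zeta$ we have $a-\frac\tau2d^cf-du=\beta+(1-\chi)a$. So the first identity in (12) gives
$$
\bar\partial s=\Big(\bar\partial\chi-i\chi\big(\beta+(1-\chi)a\big)^{0,1}\Big)\,e^{-\tau f/2+iu}\,\zeta.
$$
By (9) and $1\le\tau\le4$, we have $e^{-\tau f}\le Ce^{-f}$. Hence
$$
|s|^2\le Ce^{-f},\qquad|\bar\partial s|^2\le C\big(|\beta|^2+R^2\mathbf 1_Z\big)e^{-f}.
$$
By (9), (11) and (13), it follows that
$$
\int|s|^2dV\le C,\qquad\int|\bar\partial s|^2dV\le CR^{-2},\qquad|s|\ge c_1\ \text{ on }B(p,1),
$$
where $c_1$ is a constant of type $c$.

Let $S$ be the orthogonal projection of $s$ to $H^0(X,L)$. By (3) and (5),
$$
\int|S|^2dV\le C,\qquad\int|s-S|^2dV\le CR^{-2},\qquad\sup_X|\nabla S|\le C_1.
$$
Put $r=\min\{1,c_1/(4C_1)\}$, which does not depend on $R$. Since $\operatorname{vol}B(p,r)\ge\kappa r^{2n}$, some point $x\in B(p,r)$ satisfies
$$
|s-S|^2(x)\le\frac{C}{\kappa r^{2n}R^2}.
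$$
Now fix $R$, a constant of type $C$, so large that the earlier conditions hold and the right side is at most $(c_1/4)^2$. Then
$$
|S(p)|\ge|s(x)|-|s-S|(x)-C_1r\ge c_1/2.
$$

On the original polarized manifold, this says $\rho_m(p)\ge c$. By (7),
$$
m\le4/t\le4R^8e^{CR^{16}}.
$$
With $R$ now fixed, the right side is at most $e^{\Lambda}$ for a suitable $\gamma(n)$. This proves Theorem 2. ∎

## 5. Proof of Theorem 1

**Noncollapsing.** Fix $x\in X$ and write $V(r)=\int_{B(x,r)}\omega^n$. The Sobolev inequality for $u=(1-\operatorname{dist}(x,\cdot))_+$ gives
$$
\tfrac14V(\tfrac12)^{1-1/n}\le2A\,V(1).
$$
By (1), $V(\frac12)\ge c_nV(1)$, and so $V(1)\ge c_nA^{-n}$. Using (1) again, $X\in\mathcal K(n,\kappa)$ with $\kappa=c_n(1+A)^{-n}$.

**A common power.** Let $\Lambda$ be as in Theorem 2, and set
$$
D=\lfloor e^\Lambda\rfloor!\,,\qquad b=D^{-n}\Lambda^{-2D},\qquad B=\Lambda.
$$
Take any member of $\mathcal K(n,\kappa)$ and any point $p$ in it. Theorem 2 gives a divisor $m$ of $D$ and a section $S\in H^0(X,L^m)$ of unit $L^2$ norm with
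$$
|S(p)|^2\ge\Lambda^{-1},\qquad\sup_X|S|^2\le\Lambda.
$$
Put $\nu=D/m$. The section $S^{\otimes\nu}$ of $L^D$ satisfies
$$
|S^{\otimes\nu}(p)|^2\ge\Lambda^{-\nu},\qquad\int_X|S^{\otimes\nu}|^2\,\frac{(D\omega)^n}{n!}\le\nu^n\Lambda^{\nu-1}.
$$
Hence $b\le\rho_D\le B$ on every member of $\mathcal K(n,\kappa)$.

**All multiples.** As in [Zha], apply this to $X_k\in\mathcal K(n,\kappa)$. The function $\rho_D$ of $X_k$ is the function $\rho_{Dk}$ of $X$. So $b\le\rho_{Dk}\le B$ for every $k\ge1$. ∎

**Remark.** A polarized manifold has volume at least $(2\pi)^n/n!$. So if $\operatorname{Ric}\ge-g$ and $\operatorname{diam}X\le d$, Bishop–Gromov comparison places $X$ in $\mathcal K(n,\kappa)$ for some $\kappa=\kappa(n,d)$. The argument above therefore also proves the partial $C^0$ estimate of Liu and Székelyhidi [LS, Theorem 1.2], with effective constants. That estimate is the only input from [LS] in Zhang's further results on the generalized Kähler–Ricci flow, whose derivation we do not revisit.
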